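\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{{\mathbb F_q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fg}{{\mathfrak g}}

\begin{document}

\title{On the lower bounds for Ihara's constant over finite fields of non-square order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that the Bassa--Beelen--Garcia--Stichtenoth lower bound for Ihara's constant $A(q)$ is not sharp for any $q=p^{2m+1}$ with $m\geq1$, the characteristics $2$ and $3$ included. For instance, $A(8)\geq 63/38$ and $A(27)\geq 26/7$, where Zink's bound gives $3/2$ and $16/5$. The method also works over prime fields, and improves on the bounds from class field towers for every prime $p\leq 13$; in particular, $A(2)\geq 1/3$, $A(3)\geq 6/11$, and $A(5)\geq 20/23$. The curves are explicit Galois covers of the projective line with one branch point, attached to the extended Dynkin diagrams $\tilde A_1$, $\tilde D_4$, and $\tilde E_6$.
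\end{abstract}

\section{Introduction}

Let $\Fq$ be a finite field of characteristic $p$. By a curve over $\Fq$ we mean one which is non-singular, projective, and absolutely irreducible. Denote by $N_q(g)$ the largest number of $\Fq$-rational points on a curve of genus $g$ over $\Fq$. Ihara's constant
$$A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}$$
measures how many points a curve of large genus can have, and controls the asymptotic parameters of algebraic geometry codes \cite{TVZ}. We refer to \cite{Be} for a survey.

Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that $A(q)\leq\sqrt q-1$. Equality holds when $q$ is a square; see \cite{Ih,TVZ}, and \cite{GS} for explicit equations. The value of $A(q)$ is not known for any other $q$. For a non-square $q$ we write
$$q=p^{2m+1},\qquad P=p^m,\qquad Q=p^{m+1}\qquad (m\geq0).$$
The main lower bounds in the literature are the following.
\begin{itemize}
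\item $A(q)\geq c\log q$ for an absolute constant $c>0$; see Serre \cite{Se}.
\item For $m\geq1$, Bassa, Beelen, Garcia, and Stichtenoth \cite{BBGS} proved that
\begin{equation}\label{bbgs}
A(q)\geq 2\left(\frac1{P-1}+\frac1{Q-1}\right)^{-1}.
\end{equation}
The case $m=1$ is due to Zink \cite{Zi}; see also \cite{BGS}.
\item For small primes, class field towers give $A(2)\geq0.3169\ldots$ and $A(3)\geq0.4928\ldots$ \cite{DM}, $A(5)\geq8/11$ \cite{AM,Te}, $A(7)\geq12/13$ and $A(11)\geq8/7$ \cite{HS}, and $A(13)\geq4/3$ \cite{LM}.
\end{itemize}
If $P$ and $Q$ are both replaced by $\sqrt q$, the right-hand side of \eqref{bbgs} becomes $\sqrt q-1$, the true value for squares. It is therefore natural to ask whether \eqref{bbgs} is an equality, at least for some $q$. We show that it never is. More precisely, we prove the following bounds.
\begin{enumerate}
\item If $p=2$ and $m\geq1$, then $\displaystyle A(q)\geq\frac{4(q^2-1)}{3Q(q+1)+5q+4}$.
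\item If $p=3$ and $m\geq1$, then $\displaystyle A(q)\geq\frac{q-1}{2P+1}$.
\item If $p\geq5$ and $m\geq0$, or if $q=3$, then $\displaystyle A(q)\geq\frac{2q(q-1)}{Q(q+1)+3q+1}$.
\item $A(2)\geq1/3$.
\end{enumerate}
They exceed \eqref{bbgs} for all $p$ and all $m\geq1$, and they exceed the six values for small primes listed above. They do not determine $A(q)$, and over large prime fields they are weaker than Serre's bound.

Our curves are defined by a matrix equation $X^{(q)}=X\,M(u)$, where $M(u)$ is a product of root elements, one for each vertex of an extended Dynkin diagram. For ordinary Dynkin diagrams, equations of this shape are due to Lusztig \cite{Lu}, who used them to describe the Deligne--Lusztig varieties of Coxeter type. The towers of \cite{BBGS} come from Frobenius-linear equations too, namely from Drinfeld modules. We estimate the genus through the size of a disc over which the cover splits. This idea is taken from the ramification theory of Fontaine \cite{Fo} and of Abbes and Saito \cite{AS}. Ramification bounds given by sums of exponents weighted by negative powers of $p$, as in Section \ref{sec:poles}, occur in Abrashkin's work on nilpotent Artin--Schreier extensions \cite{Ab}. We prove directly what we need.

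Section \ref{sec:prel} collects the facts on Chevalley groups which are used later. The curves are constructed in Section \ref{sec:curves}, where their genus is bounded. Sections \ref{sec:odd} and \ref{sec:even} treat odd and even $q$, respectively. In Section \ref{sec:new} the results are compared with the earlier bounds.

\section{Preliminary results}\label{sec:prel}

In this section and the next one, $q$ is any power of $p$. For a matrix $X$, we denote by $X^{(q)}$ the matrix obtained by raising each entry to the $q$-th power.

\begin{theorem}\label{lang}{\rm (Lang \cite{La})}
Let $U$ be a connected linear algebraic group over $\Fq$. The map $U\to U$, $X\mapsto X^{-1}X^{(q)}$, is a finite \'etale Galois cover, whose group is $U(\Fq)$ acting by left multiplication.
\end{theorem}

Let $\Phi$ be a root system of type $A_1$, $D_4$, or $E_6$, with $(\alpha,\alpha)=2$ for all $\alpha\in\Phi$. Let $\fg$ be the corresponding Chevalley Lie algebra over $\Fq$; see \cite[Chapter 4]{Ca}. Its Chevalley basis $\cE$ consists of the vectors $e_\alpha$ for $\alpha\in\Phi$ and of the vectors $h_\alpha=[e_\alpha,e_{-\alpha}]$ for $\alpha$ simple. Let $\kappa$ be the invariant symmetric bilinear form with $\kappa(e_\alpha,e_{-\alpha})=1$ and $\kappa(h_\alpha,h_\beta)=(\alpha,\beta)$, all other pairs of basis vectors being orthogonal. For $z$ in a commutative $\Fq$-algebra, the root element $x_\alpha(z)$ is the linear map
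\begin{equation}\label{root}
x_\alpha(z):\ y\mapsto y+z\,[e_\alpha,y]-z^2\kappa(e_\alpha,y)\,e_\alpha .
\end{equation}
It preserves the bracket and $\kappa$, and $x_\alpha(z+z')=x_\alpha(z)x_\alpha(z')$. Moreover,
\begin{equation}\label{action}
x_\alpha(z)e_\beta=\begin{cases} e_\beta & \textrm{if }(\alpha,\beta)\geq0,\\ e_\beta\pm z\,e_{\alpha+\beta} & \textrm{if }(\alpha,\beta)=-1.\end{cases}
\end{equation}

Let $\theta$ be the highest root. The vertices of the extended Dynkin diagram are the simple roots and $-\theta$. We list them in an arbitrary order as $\beta_1,\ldots,\beta_r$. For an indeterminate $t$, put
$$x_i(z)=x_{\beta_i}(\tau_i z),\qquad\textrm{where}\quad \tau_i=\begin{cases} t&\textrm{if }\beta_i=-\theta,\\ 1&\textrm{otherwise.}\end{cases}$$
Let $W=\langle s_1,\ldots,s_r\rangle$ be the Coxeter group of the extended diagram. It is infinite and irreducible.

\begin{theorem}\label{IM}{\rm (Iwahori--Matsumoto \cite[\S 2]{IM})}
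Let $\mathcal G$ be the group generated by the $x_\alpha(z)$ with $\alpha\in\Phi$ and $z\in\Fq((t^{-1}))$. Let $B$ be its Iwahori subgroup attached to the negative roots. Then $\mathcal G$ is the disjoint union of the double cosets $BwB$ with $w\in W$, and $BwB\cdot Bs_iB=Bws_iB$ whenever $ws_i$ is longer than $w$.
\end{theorem}

Here $B$ contains $b_i=x_{-\beta_i}(\tau_i^{-1})$, and $s_i$ is represented by $b_i^{-1}x_i(1)b_i^{-1}$. Hence $x_i(1)\in Bs_iB$.

\begin{theorem}\label{speyer}{\rm (Speyer \cite{Sp})}
In an infinite irreducible Coxeter group with simple generators $s_1,\ldots,s_r$, the word $(s_1\cdots s_r)^k$ is reduced for every $k\geq1$.
\end{theorem}

\begin{lemma}\label{order}
The automorphism $x_1(1)\cdots x_r(1)$ of $\fg\otimes\Fq[t]$ has infinite order.
\end{lemma}

\begin{proof}
By Theorems \ref{IM} and \ref{speyer}, its $k$-th power lies in $B(s_1\cdots s_r)^kB$. For $k\geq1$ this double coset is disjoint from $B$.
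\end{proof}

\section{The curves attached to an extended Dynkin diagram}\label{sec:curves}

Fix powers $w_1,\ldots,w_r\geq1$ of $p$, and define
$$M(u)=x_1(u^{w_1})\,x_2(u^{w_2})\cdots x_r(u^{w_r}).$$
For $n\geq1$ let $V_n=\fg\otimes\Fq[t]/(t^n)$. We regard $V_n$ as an $\Fq$-vector space with basis $\{t^ke\mid e\in\cE,\ 0\leq k<n\}$, and write all vectors and matrices with respect to this basis.

Let $U_n\leq{\rm GL}(V_n)$ be the algebraic group generated by the one-parameter groups $x_1,\ldots,x_r$. It is connected and defined over $\Fq$ by \cite[Proposition 2.2]{Bo}. Its elements commute with $t$, and preserve the bracket and the $t$-bilinear extension of $\kappa$. Modulo $t$ only the simple root groups remain, so that $U_n$ is unipotent.

Let $\cX_n$ be the non-singular projective model of an $\Fq$-irreducible component of
\begin{equation}\label{curve}
\left\{(u,X)\in\mathbb A^1\times U_n\ \middle|\ X^{(q)}=X\,M(u)\right\}.
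\end{equation}
We first count rational points on $\cX_n$. Then we bound its genus in terms of the poles of the entries of $X$, and finally we give a tool for estimating those poles.

\subsection{The rational points of $\cX_n$}

\begin{proposition}\label{points}
Let $N_n$ be the degree of $u:\cX_n\to\mathbb P^1$.
\begin{itemize}
\item[(i)] $\cX_n$ is absolutely irreducible, and $|\cX_n(\Fq)|\geq N_n$.
\item[(ii)] The cover $u$ is Galois, unramified over $\mathbb A^1$, and totally ramified over $\infty$.
\item[(iii)] $N_n\to\infty$ as $n\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{lang}, the scheme \eqref{curve} is a finite \'etale cover of $\mathbb A^1$, on whose geometric fibres the $p$-group $U_n(\Fq)$ acts regularly. Hence our component is non-singular, and is Galois over $\mathbb A^1$ with group a $p$-group $G$.

{\it (i)}: since $M(0)=1$, all points over $u=0$ are rational. A non-singular irreducible curve with a rational point is absolutely irreducible.

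{\it (ii)}: suppose that an inertia group over $\infty$ is a proper subgroup of $G$. Then it lies in a normal subgroup of index $p$. This gives an absolutely irreducible unramified cover of $\mathbb P^1$ of degree $p$, contradicting the Riemann--Hurwitz formula.

{\it (iii)}: a point $(1,X)$ satisfies $X^{(q^k)}=X\,M(1)^k$. Its degree over $\Fq$ is therefore the order of $M(1)$ modulo $t^n$. This degree is at most $N_n$, and tends to infinity by Lemma \ref{order}.
\end{proof}

\subsection{The genus of $\cX_n$}

Fix $n$. Let $N=N_n$, let $L=\Fq(\cX_n)$, and let $v$ be the normalized valuation at the unique pole of $u$. For $f\in L$ put
$$\partial(f)=-v(f)/N,$$
so that $\partial(u)=1$ and $\partial(0)=-\infty$. For a vector over $L$, let $\partial$ be the maximum over its coordinates. From now on $X\in U_n(L)$ is the matrix of coordinate functions, and
$$X_0=X,\qquad X_i=X_{i-1}\,x_i(u^{w_i})\quad(1\leq i\leq r).$$

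\begin{proposition}\label{genus}
Let $\eta>0$, and suppose that for every $n$
\begin{equation}\label{hyp}
\partial(X_{i-1}e_{\beta_i})\leq\eta\,w_i\qquad(1\leq i\leq r).
\end{equation}
Then $2g(\cX_n)-2\leq\eta N_n-1$ for every $n$, and $A(q)\geq2/\eta$.
\end{proposition}

\begin{proof}
Since $L/\Fq(u)$ is separable, Hensel's lemma provides a homomorphism of $\Fq$-algebras $T:L\to L[[z]]$ with
$$T(u)=u+z,\qquad T(f)\equiv f+\frac{df}{du}\,z\pmod{z^2}.$$
Consider the subring
$$\cR=\Big\{\sum_{k\geq0}c_kz^k\in L[[z]]\ \Big|\ \partial(c_k)\leq k\eta\ \textrm{ for all }k\Big\}.$$
It contains $z$ and is closed in the $z$-adic topology.

We show that $Y=T(X)X^{-1}$ has entries in $\cR$. Let $C_i=X_{i-1}\,x_i(z^{w_i})\,X_{i-1}^{-1}$. As $w_i$ is a power of $p$, we have $X_{i-1}\,x_i((u+z)^{w_i})=C_iX_i$. Therefore
$$X\,M(u+z)=C\,X\,M(u),\qquad\textrm{with}\quad C=C_1\cdots C_r.$$
Put $E=X_{i-1}e_{\beta_i}$. Since $X_{i-1}$ commutes with $t$ and preserves the bracket and $\kappa$, Equation \eqref{root} gives
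$$C_i^{-1}:\ y\mapsto y-\tau_iz^{w_i}[E,y]-\tau_i^2z^{2w_i}\kappa(E,y)E .$$
The structure constants lie in $\Fq$. Hence \eqref{hyp} shows that each $C_i^{-1}$, and thus $C^{-1}$, has entries in $\cR$. Applying $T$ to the equation in \eqref{curve} yields $T(X)^{(q)}=T(X)M(u+z)$, that is, $Y^{(q)}=YC$. It follows that
$$Y=Y^{(q^k)}\,(C^{-1})^{(q^{k-1})}\cdots(C^{-1})^{(q)}\,C^{-1}\qquad(k\geq1).$$
As $Y\equiv1\pmod z$, the first factor tends to $1$ when $k\to\infty$. So $Y$ has entries in $\cR$.

Now let $f\in L$ be a nonzero function with no poles other than the pole of $u$. We show that
\begin{equation}\label{derivative}
\partial(df/du)\leq\partial(f)+\eta .
\end{equation}
Since \eqref{curve} is non-singular and $\det X=1$, the function $f$ is a polynomial in $u$ and in the entries of $X$. As $T(X)=YX$, the series $T(f)$ belongs to the $L$-span $L\cR$ of $\cR$. Fix $\rho>\eta$. For a series $\sum c_kz^k$ in the ring $L\cR$, the numbers $\partial(c_k)-k\rho$ tend to $-\infty$; denote their maximum by $\|\sum c_kz^k\|$. This is the logarithm of a Gauss norm, so that
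$$\|fg\|=\|f\|+\|g\|,\qquad\|f+g\|\leq\max\{\|f\|,\|g\|\}\qquad\textrm{for all }f,g\in L\cR.$$
All Galois conjugates of our function $f$ have the same pole order. Hence its characteristic polynomial gives a relation $f^N+d_1f^{N-1}+\cdots+d_N=0$ with $d_k\in\Fq[u]$ and $\partial(d_k)\leq k\,\partial(f)$. Apply $T$ to this relation, and note that $\|d_k(u+z)\|\leq\partial(d_k)$. If $\|T(f)\|>\partial(f)$, then the term $T(f)^N$ is strictly larger than all the others, which is impossible. Thus $\|T(f)\|\leq\partial(f)$. The coefficient of $z$ gives $\partial(df/du)\leq\partial(f)+\rho$, and \eqref{derivative} follows by letting $\rho\to\eta$.

By the Riemann--Roch theorem we can choose $f$ with $p\nmid v(f)$. Then $v(df)=v(f)-1$, while \eqref{derivative} reads $v(df/du)\geq v(f)-\eta N$. The differential $du$ has neither zeros nor poles over $\mathbb A^1$. Therefore
$$2g(\cX_n)-2=v(du)=v(df)-v(df/du)\leq\eta N-1 .$$
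By Proposition \ref{points}, $|\cX_n(\Fq)|\geq N_n\to\infty$. The Hasse--Weil bound forces $g(\cX_n)\to\infty$, and so $A(q)\geq2/\eta$.
\end{proof}

\subsection{The poles of the entries of $X$}\label{sec:poles}

In all our applications the data satisfy the following conditions, for some positive integers $a,b,h$ and some power $S$ of $p$.
\begin{itemize}
\item The vertices are split into two sets $I=\{\beta_1,\ldots,\beta_s\}$ and $J=\{\beta_{s+1},\ldots,\beta_r\}$, each consisting of mutually orthogonal roots, and $w_i=S$ for $\beta_i\in J$.
\item There is a linear form $\omega$ with $\omega(\beta_i)=a\,w_i$ for $\beta_i\in I$, with $\omega(\beta_i)=-b$ for $\beta_i\in J$, and with $|\omega(\alpha)|\leq h$ for all $\alpha\in\Phi$.
\end{itemize}
Write $M(u)=M_IM_J$, where $M_I$ is the product of the first $s$ factors. By \eqref{action}, condition \eqref{hyp} takes the form
\begin{equation}\label{hyp2}
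\partial(Xe_{\beta_i})\leq\eta\,w_i\quad\textrm{for }\beta_i\in I,\qquad\qquad \partial(XM_Ie_{\beta_i})\leq\eta\,S\quad\textrm{for }\beta_i\in J.
\end{equation}
Give the weight $\omega(\alpha)$ to $e_\alpha$, and the weight $0$ to $h_\alpha$. This is a grading of $\fg$ by integers in $[-h,h]$. Define
$$F(k)=\max\{\partial(Xe)\mid e\in\cE\textrm{ has weight }k\},\qquad F^*=\max_kF(k),$$
with $\max\emptyset=-\infty$. The number $F^*$ is finite, because $X$ is invertible. Since $X$ commutes with $t$, we have $\partial(Xy)\leq F(k)$ for every $\Fq[t]$-linear combination $y$ of basis vectors of weight $k$.

\begin{lemma}\label{poles}
For every $k$,
$$q\,F(k)\leq\max\big\{jS+j'+F(k-jb+j'a)\big\},$$
where $j,j'$ range over the non-negative integers with $k-jb\geq-h$ and $k-jb+j'a\leq h$.
\end{lemma}

\begin{proof}
Let $e\in\cE$ have weight $k$. By \eqref{root}, every factor $u^S$ produced by $M_J$ lowers the weight by $b$, and every factor $u$ produced by $M_I$ raises it by $a$. Hence $M_IM_Je$ is a sum of terms $u^{jS+j'}y$, where $j,j'$ are as stated and $y\in V_n$ has weight $k-jb+j'a$. The claim follows from $q\,\partial(Xe)=\partial(X^{(q)}e)=\partial(XM_IM_Je)$.
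\end{proof}

\section{$q$ is odd}\label{sec:odd}

In this section $q=p^{2m+1}$ is odd, and we use the diagram $\tilde D_4$.

\begin{theorem}\label{odd}
\begin{itemize}
\item[(i)] If $p=3$ and $m\geq1$, then
$$A(q)\geq\frac{q-1}{2P+1}.$$
\item[(ii)] If $p\geq5$ and $m\geq0$, or if $q=3$, then
$$A(q)\geq\frac{2q(q-1)}{Q(q+1)+3q+1}.$$
\end{itemize}
\end{theorem}

\begin{proof}
The diagram has a central vertex $\gamma$, joined to four mutually orthogonal roots $\lambda_1,\ldots,\lambda_4$. Take $I=\{\gamma\}$ with exponent $1$, and $J=\{\lambda_1,\ldots,\lambda_4\}$ with exponent $S=P$. The form $\omega(\alpha)=(\alpha,\gamma)$ satisfies the conditions of Section \ref{sec:poles} with $a=2$, $b=1$, $h=2$.

In Lemma \ref{poles} we have $j\leq k+2\leq4$ and $j'\leq2$. Thus $qF^*\leq4P+2+F^*$, that is,
$$F^*\leq\varphi:=\frac{4P+2}{q-1}.$$
For $k=1$ we have $j\leq3$, whence $F(1)\leq(3P+2+\varphi)/q=\varphi-P/q$.

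Now $\partial(Xe_\gamma)\leq\varphi$. Also, $M_Ie_{\lambda_i}=e_{\lambda_i}\pm u\,e_{\lambda_i+\gamma}$, where $e_{\lambda_i+\gamma}$ has weight $1$. So
$$\partial(XM_Ie_{\lambda_i})\leq\max\{\varphi,\,1+F(1)\}\leq1+\varphi-\frac Pq .$$
Therefore \eqref{hyp2} holds with $\eta=\max\{\varphi,\varphi'\}$, where
\begin{equation}\label{phiprime}
\varphi'=\frac{1+\varphi}{P}-\frac1q=\frac{Q(q+1)+3q+1}{q(q-1)}.
\end{equation}
The number $q(q-1)(\varphi'-\varphi)=q(Q-4P+1)+Q+1$ is negative in case {\it (i)} and positive in case {\it (ii)}. Proposition \ref{genus} completes the proof.
\end{proof}

\section{$q$ is even}\label{sec:even}

In this section $q=2^{2m+1}$. The cases $m=0$ and $m\geq1$ need different diagrams.

\subsection{$q=2$}

\begin{theorem}\label{two}
$A(2)\geq1/3$.
\end{theorem}

\begin{proof}
We use the diagram $\tilde A_1$, at first with arbitrary $q$ and $S$. Take $I=\{\theta\}$ with exponent $1$, $J=\{-\theta\}$ with exponent $S$, and $\omega(\theta)=1$. Then $a=b=h=1$, and $j,j'\leq2$ in Lemma \ref{poles}. Hence $F^*\leq(2S+2)/(q-1)$. The vector $M_Ie_{-\theta}$ has degree $2$ in $u$, so that $\partial(XM_Ie_{-\theta})\leq2+F^*\leq2(q+S)/(q-1)$. Thus \eqref{hyp2} holds with
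\begin{equation}\label{rankone}
\eta=\frac{2\left(\max\{S,q/S\}+1\right)}{q-1}.
\end{equation}
For $q=2$ and $S=1$ we get $\eta=6$, and Proposition \ref{genus} applies.
\end{proof}

\begin{remark}
If $q$ is a square and $S=\sqrt q$, then \eqref{rankone} gives $2/\eta=\sqrt q-1$. This is the known value of $A(q)$, so the constant $2$ in Proposition {\rm\ref{genus}} cannot be increased.
\end{remark}

\subsection{$q\geq8$}

Here $P\geq2$, $Q=2P$, and $q=2P^2$.

\begin{theorem}\label{even}
If $q=2^{2m+1}$ with $m\geq1$, then
$$A(q)\geq\frac{4(q^2-1)}{3Q(q+1)+5q+4}.$$
\end{theorem}

\begin{proof}
We use the diagram $\tilde E_6$. It has a central vertex $\gamma$ and three arms $(\mu_i,\lambda_i)$, $i=1,2,3$, where $\mu_i$ is joined to $\gamma$ and to the end vertex $\lambda_i$. Take $I=\{\gamma,\lambda_1,\lambda_2,\lambda_3\}$, with exponent $2$ for $\gamma$ and exponent $1$ for each $\lambda_i$. Take $J=\{\mu_1,\mu_2,\mu_3\}$ with exponent $S=Q$. Let
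$$\omega(\alpha)=(\alpha,\xi),\qquad\textrm{where}\quad\xi=\frac13\sum_{i=1}^3(\lambda_i-4\mu_i).$$
Then $\omega(\gamma)=4$, $\omega(\lambda_i)=2$, $\omega(\mu_i)=-3$, and $(\xi,\xi)=14$. In particular $\omega$ is integral on $\Phi$, and the Cauchy--Schwarz inequality gives $|\omega(\alpha)|\le\sqrt{28}<6$ for $\alpha\in\Phi$. So the conditions of Section \ref{sec:poles} hold with $a=2$, $b=3$, $h=5$.

Define $\varphi$ and $\psi$ by
\begin{equation}\label{system}
q\varphi=3Q+5+\psi,\qquad q\psi=3Q+4+\varphi .
\end{equation}
Then
$$\varphi=\frac{3Q(q+1)+5q+4}{q^2-1},\qquad 0<\varphi-\psi=\frac1{q+1}<1 .$$
We claim that
\begin{equation}\label{three}
F^*\leq\varphi,\qquad F(5)\leq\psi,\qquad F(3)\leq\varphi-\frac{Q+1}q .
\end{equation}
Let $\delta=\max\{F^*-\varphi,\,F(5)-\psi\}$, and apply Lemma \ref{poles}.
\begin{itemize}
\item For any $k$ we have $j\leq3$ and $j'\leq5$. If $j'=5$, then $k-3j=-5$ and $k-3j+2j'=5$. Hence
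$$qF^*\leq3Q+\max\{5+\psi,\,4+\varphi\}+\delta=q\varphi+\delta.$$
\item For $k=5$ we have $k-3j\neq-5$, so that $j'\leq4$. Hence
$$qF(5)\leq3Q+4+\varphi+\delta=q\psi+\delta.$$
\end{itemize}
These two inequalities give $q\delta\leq\delta$, that is, $\delta\leq0$. For $k=3$ we have $j\leq2$ and $j'\leq4$, and $j'=4$ forces $k-3j+2j'=5$. Therefore
$$qF(3)\leq2Q+\max\{4+\psi,\,3+\varphi\}=q\varphi-Q-1,$$
and \eqref{three} is proved.

We also need the inequalities
\begin{equation}\label{star}
(P-1)\varphi\geq3-\frac{Q+1}q\geq2 .
\end{equation}
The second one is clear. For $P=2$, the first one reads $152/63\geq19/8$. For $P\geq4$, Equation \eqref{system} gives
$$q(P-1)\varphi>(P-1)(6P+5)=3q-P-5\geq3q-Q-1.$$

We now check \eqref{hyp2} with $\eta=\varphi/2$, using \eqref{action}. All linear combinations below have coefficients in $\Fq[t]$.
\begin{itemize}
\item The vertex $\gamma$ has exponent $2$, and $\partial(Xe_\gamma)\leq\varphi=2\eta$.
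\item The vector $M(u)e_{\lambda_i}$ is a linear combination of $e_{\lambda_i}$, $u^Qe_{\lambda_i+\mu_i}$, and $u^{Q+2}e_{\lambda_i+\mu_i+\gamma}$. By \eqref{star},
$$q\,\partial(Xe_{\lambda_i})\leq2(P+1)+\varphi\leq(P^2-1)\varphi+\varphi=q\eta .$$
\item The vector $M_Ie_{\mu_i}$ is a linear combination of $e_{\mu_i}$, $u\,e_{\mu_i+\lambda_i}$, $u^2e_{\mu_i+\gamma}$, and $u^3e_{\mu_i+\lambda_i+\gamma}$. The last basis vector has weight $3$. By \eqref{three} and \eqref{star},
$$\partial(XM_Ie_{\mu_i})\leq\max\{2+\varphi,\,3+F(3)\}\leq3+\varphi-\frac{Q+1}q\leq P\varphi=\eta Q .$$
\end{itemize}
Proposition \ref{genus} now gives $A(q)\geq4/\varphi$.
\end{proof}

\section{New lower bounds for Ihara's constant}\label{sec:new}

\begin{theorem}\label{strict}
For every prime $p$ and every $m\geq1$, the inequality \eqref{bbgs} is strict.
\end{theorem}

\begin{proof}
It is enough to show that the value of $\eta$ used in the proof of Theorem \ref{odd} or Theorem \ref{even} is smaller than
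$$\eta_0=\frac1{P-1}+\frac1{Q-1}=\frac{P+Q-2}{q+1-P-Q}.$$
\begin{itemize}
\item Suppose $p=2$. From \eqref{system} and $\psi<\varphi$ we get $\eta<(6P+5)/(2q-2)$. This is smaller than $\eta_0$, because
$$(6P+5)(q+1-3P)-(3P-2)(2q-2)=1-3P<0.$$
\item Suppose $p=3$. Then $\eta=(4P+2)/(q-1)$, and
$$(4P+2)(q+1-4P)-(4P-2)(q-1)=-4P^2<0.$$
\item Suppose $p\geq5$. Then $P\geq5$ and $q\geq5P^2$, so that $(4P+2)/(q-1)<1/P$. By \eqref{phiprime}, $\eta<1/P+1/P^2<1/(P-1)<\eta_0$.\qedhere
\end{itemize}
\end{proof}

Table \ref{table} compares Theorems \ref{odd}, \ref{two}, and \ref{even} with the bounds of \cite{AM,BBGS,DM,HS,LM,Te,Zi} and with the upper bound of \cite{DV}. Decimal expansions are truncated.

\begin{table}[H]
\caption{Lower bounds for $A(q)$ over some small fields}\label{table}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline $q$ & earlier bound & this paper & $\sqrt q-1$\\
\hline $2$ & $0.316$ & $1/3=0.333$ & $0.414$\\
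\hline $3$ & $0.492$ & $6/11=0.545$ & $0.732$\\
\hline $5$ & $0.727$ & $20/23=0.869$ & $1.236$\\
\hline $7$ & $0.923$ & $14/13=1.076$ & $1.645$\\
\hline $11$ & $1.142$ & $110/83=1.325$ & $2.316$\\
\hline $13$ & $1.333$ & $52/37=1.405$ & $2.605$\\
\hline $2^3$ & $1.500$ & $63/38=1.657$ & $1.828$\\
\hline $2^5$ & $4.200$ & $1023/239=4.280$ & $4.656$\\
\hline $2^7$ & $9.545$ & $16383/1709=9.586$ & $10.313$\\
\hline $3^3$ & $3.200$ & $26/7=3.714$ & $4.196$\\
\hline $3^5$ & $12.235$ & $242/19=12.736$ & $14.588$\\
\hline $5^3$ & $6.857$ & $15500/1763=8.791$ & $10.180$\\
\hline
\end{tabular}
\end{center}
\end{table}

\begin{remark}
For $q=8$ and $q=27$, the new bounds remove about half of the gap between Zink's bound and the Drinfeld--Vl\u{a}du\c{t} bound. Whether $A(q)=\sqrt q-1$ for some non-square $q$ remains open.
\end{remark}

\end{document}
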